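# The double points of planar Brownian motion are totally disconnected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of double points of planar Brownian motion is almost surely totally disconnected. This answers a question from the list of open problems in the book of Mörters and Peres. The same holds for the intersection of two independent planar Brownian paths. The main step shows that two independent Gaussian free fields cannot both stay nonnegative along the same macroscopic route.

## 1. Introduction

Let $B$ be a planar Brownian motion, and let

$$\mathcal D=\{x\in\mathbb R^2: B_s=B_t=x\text{ for some }0\le s<t\}$$

be its set of double points. Mörters and Peres [MP, *Selected open problems*] ask whether $\mathcal D$ is totally disconnected. To my knowledge the question has remained open.

**Previous results.** The set $\mathcal D$ has Hausdorff dimension $2$ (Taylor [Ta]), so a dimension bound cannot settle the question. Earlier results exclude only special connected subsets.

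- Pemantle [Pe] proved that the Brownian path contains no line segment.
- Kiefer and Mörters [KM] computed the dimension of the double points on the Brownian frontier. It is less than $1$, so these particular double points form a totally disconnected set.

For free fields, the closest result is due to Aru, Garban and Sepúlveda [AGS]. They show that a lattice free field with at least two components has no macroscopic boundary cluster on which its norm is bounded, or grows very slowly with the size of the box. We need a statement of this kind for an unbounded constraint, namely that both components are nonnegative. This constraint holds at a positive fraction of the sites. We must also allow the two components to use slightly different paths.

**New results.** A *continuum* means a compact connected set with more than one point.

**Theorem 1.** Almost surely, $\mathcal D$ has topological dimension zero. In particular, every connected subset of $\mathcal D$ has at most one point. The same holds for $B^1[0,\infty)\cap B^2[0,\infty)$, where $B^1,B^2$ are independent planar Brownian motions with arbitrary starting points.

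**Corollary 2.**

(a) Almost surely, in every continuum $\Gamma\subset B[0,\infty)$, the points visited exactly once form a dense $G_\delta$ subset of $\Gamma$.

(b) Almost surely, any two points of $\mathbb R^2\setminus\mathcal D$ are joined by an arc containing no double point.

(c) Let $S^1,S^2$ be independent simple random walks on $\mathbb Z^2$ started at $0$. The largest diameter of a nearest-neighbour connected subset of $S^1[0,n]\cap S^2[0,n]$ is $o(\sqrt n)$ in probability.

The free field statement behind these results is Theorem 3 below.

**Method.** Beffara [Be], following Lawler [La], attaches an exponent to each member of a family of scale-by-scale constraints around a point. If the exponent exceeds $2$, no point satisfies the constraint. Since the constraint depends on the unknown point, he thickens it before taking a first moment.

Our argument resembles this scheme, with a different family of constraints. They are indexed by a pair of heights $v\in\mathbb R^2$, and thickened by a tolerance $\delta$. The proof has three steps.

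1. Consider circuits made of at most $k$ pieces, on each of which one of the two fields avoids its height $v_i$. For large $k$, the exponent for having no such circuit at a fixed fraction of scales exceeds $2$. The reason is that two critical loop soups add up to a supercritical one (Section 3).
2. Such circuits are unlikely to cross a common boundary of the two fields near which their conditional means are within $\delta$ of $v$ (Section 4).
3. If both fields are nonnegative on a common boundary, Fatou's theorem gives a point at which step 2 applies at a fixed fraction of scales (Section 5).

No theorem from [Be] is used. Harmonic measure was used in free field percolation, for a different purpose, by Ding and Li [DL].

## 2. Setting

Write $D(x,r)$ for the open disc and $A(x;r,s)=\{y:r<|y-x|<s\}$. Put $V=D(0,2)$. A closed path *goes around* an annulus if it lies in the annulus and has nonzero winding number about the centre. Such a path meets every connected set joining the two boundary circles. Constants $c,C$ are universal unless stated otherwise.

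Fix an integer $R\ge6$ and let $\Lambda=(-R,R)^2$. The cable graph $G_N$ is the union of the closed edges of $N^{-1}\mathbb Z^2$ contained in $\overline\Lambda$. The distance $d$ is always Euclidean. For the energy $\mathcal E(f)=\int_{G_N}(f')^2$, however, each edge is given length $1$.

Let $K$ be compact and connected, with $\partial\Lambda\subset K\subset G_N$. The *free field vanishing on $K$*, written $\psi^K$, is the continuous centred Gaussian field whose Cameron–Martin space is $\{f:f|_K=0,\ \mathcal E(f)<\infty\}$, with squared norm $\mathcal E(f)$. Its *clusters* are the components of $\{\psi^K\ne0\}$. Put

$$\operatorname{cap}_K(F)=\inf\{\mathcal E(f):f|_K=0,\ f|_F\ge1\}.$$

### Quoted results

Loop soup intensities $\alpha$ are normalised as in [L1, L2], so the central charge is $2\alpha$.

**(F1) Markov property** ([L1]; [ALS, Proposition 2.1]). Let $\varphi=a+\psi^{\partial\Lambda}$. Let $K\supset\partial\Lambda$ be a random compact connected set that is optional: for every open $O$, the event $\{K\subset O\}$ is determined by $\varphi|_O$. Let $h$ be the harmonic extension of $\varphi|_K$. Given $(K,h)$, the field $\varphi-h$ has the law of $\psi^K$.

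**(F2) Isomorphism theorems** ([L1]; [ALS, Section 2]).

- The clusters of $\psi^K$ have the law of the clusters of the cable loop soup of intensity $1/2$ in $G_N\setminus K$. Away from $K$, the lattice steps of these loops form a random walk loop soup of intensity $1/2$.
- For $u\in\mathbb R$, the field $\frac12(u+\psi^{\partial\Lambda})^2$ has the law of the occupation field of the soup in $G_N\setminus\partial\Lambda$ together with an independent Poisson process of excursions from $\partial\Lambda$. This occupation field is positive on every closed edge traversed by a loop or an excursion.
- The number of excursions hitting a set $S$ of interior vertices is Poisson with mean $\frac12u^2\operatorname{cap}_{\partial\Lambda}(S)$. After their first visits to $S$, their lattice steps are independent simple random walks stopped on $\partial\Lambda$.

**(F3) Capacity of a cluster** ([DPR, Theorem 1.1]). Let $o\notin K$ be a vertex, let $\mathcal C_o$ be its cluster, and let $g=\operatorname{Var}\psi^K(o)=1/\operatorname{cap}_K(\{o\})$. Then

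$$\mathbb E\, e^{-s\operatorname{cap}_K(\mathcal C_o)}=\mathbb P\big(|\psi^K(o)|\ge\sqrt{2s}\big),\qquad s\ge0.$$

The right side equals $\frac2\pi\int_0^{\pi/2}e^{-s/(g\sin^2\theta)}d\theta$. Hence

$$\mathbb P\big(\operatorname{cap}_K(\mathcal C_o)>t\big)=\tfrac2\pi\arcsin\big((gt)^{-1/2}\big),\qquad t\ge1/g. \tag{1}$$

**(F4) Supercritical loop soups** ([SW, Theorem 1.5]; see [L2, Section 1] for the normalisation). In a Brownian loop soup of intensity $\alpha>1/2$ in a bounded simply connected domain, almost surely any two loops are joined by a finite chain of successively intersecting loops.

**(F5) Approximation of loops** ([LT]). The Brownian loop soup and the random walk loop soup on $N^{-1}\mathbb Z^2$ of the same intensity can be coupled as follows. Fix a bounded region and $\epsilon>0$. With probability tending to $1$ as $N\to\infty$, every Brownian loop in the region with duration at least $\epsilon$ is within uniform distance $\epsilon$ of a random walk loop, up to reparametrisation.

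### The theorem on two fields

Fix $a>0$, and let $\varphi_1,\varphi_2$ be independent copies of $a+\psi^{\partial\Lambda}$.

For $\eta\ge1/N$, an **$\eta$-pair** is a quadruple $(K^1,K^2,h_1,h_2)$ such that, for $i=1,2$:

- $K^i$ is compact and connected, and $\partial\Lambda\subset K^i\subset G_N\setminus D(0,1/2)$;
- every point of $K^i\cap V$ is within distance $\eta$ of $K^{3-i}$;
- $h_i:G_N\to[0,\infty)$ is continuous, and harmonic off $K^i$.

A random $\eta$-pair is **Markov** if, conditionally on it, the fields $\varphi_i-h_i$ are independent with the laws of $\psi^{K^i}$. A pair **penetrates** if $K^1$ meets $\overline D(0,3/2)$.

**Theorem 3.** With the supremum taken over all Markov $\eta$-pairs on $G_N$,

$$\lim_{\eta\downarrow0}\ \limsup_{N\to\infty}\ \sup\ \mathbb P(\text{the pair penetrates})=0.$$

In particular, the probability that some path from $\partial\Lambda$ to $\overline D(0,3/2)$ has $\varphi_1\ge0$ and $\varphi_2\ge0$ throughout tends to $0$; see Section 7.1.

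## 3. Every point is surrounded by many circuits

Two paths *meet stably* if any two paths sufficiently close to them in the uniform distance intersect. A path *stably encircles* an annulus if the range of every sufficiently close path contains a closed path going around that annulus. The following lemma is standard; compare [BCL].

**Lemma 4.** Let $\gamma$ be a fixed nonconstant path whose range has zero area, and let $t>0$. Almost surely, if $B|_{[0,t]}$ meets $\gamma$, then the two paths meet stably.

*Proof.* Brownian motion from $0$ stably encircles $A(0;1,2)$ by time $1$ with positive probability. Indeed, it suffices to follow closely a smooth path that goes round the annulus and crosses itself transversally. By scaling and Blumenthal's law, there are almost surely arbitrarily small $\rho$ such that it stably encircles $A(0;\rho,2\rho)$ by time $\rho^2$.

Apply this at the first hitting time $\tau$ of $\gamma$. Almost surely $\tau\ne t$, because $\gamma$ has zero area. On $\{\tau<t\}$, choose such a $\rho$ with $\rho^2<t-\tau$ and with $\gamma$ not contained in $D(B_\tau,3\rho)$. Every path close to $\gamma$ crosses $A(B_\tau;\rho,2\rho)$, so it meets every path close to $B|_{[0,t]}$. ∎

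By the Markov property, the lemma applies to the pieces of one Brownian path on two disjoint closed time intervals. It also applies to all pairs of distinct loops in a Brownian loop soup. This follows from the Mecke formula and the absolute continuity of a Brownian bridge before its terminal time.

For $v\in\mathbb R^2$, a **$(k,v)$-circuit** in an annulus is a closed path in $G_N$ that goes around the annulus and is a concatenation of at most $k$ paths, on each of which either $\varphi_1-v_1$ has no zero or $\varphi_2-v_2$ has no zero. Put

$$A_j(x)=A(x;2^{-j},2^{1-j}),\qquad \mathcal X_n=2^{-n-1}\mathbb Z^2\cap V.$$

Let $\mathrm{Bad}(n,k,v)$ be the event that, for some $x\in\mathcal X_n$, at least $n/8$ of the annuli $A_1(x),\dots,A_n(x)$ contain no $(k,v)$-circuit.

**Proposition 5.** There is a universal $k$ such that, for all $n\ge1$ and $v\in\mathbb R^2$,

$$\limsup_{N\to\infty}\mathbb P\big(\mathrm{Bad}(n,k,v)\big)\le C2^{-n}.$$

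*Proof.* Apply (F2) independently to the two fields $\varphi_i-v_i$, with $u=a-v_i$. This gives independent random walk loop soups $\mathcal L_1,\mathcal L_2$ of intensity $1/2$ such that $\varphi_i-v_i$ has no zero on any loop of $\mathcal L_i$. Their union $\mathcal L$ has intensity $1$.

Consider a Brownian loop soup of intensity $1$ in $A(0;1,2)$. Choose one loop in the upper half of the annulus and one in the lower half. Slitting the annulus along the positive or the negative real axis gives two simply connected domains. By (F4), the chosen loops are joined by a finite chain in each domain. Going out along one chain and back along the other gives a closed path around the annulus. By Lemma 4, this remains true after any sufficiently small perturbation of these finitely many loops.

Put $q=2^{-32}$. Choose $k$ so that, with probability at least $1-q$, there are two such chains whose lengths sum to at most $k$.

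Now fix $x$ and $j$. Consider the event that some closed path around $A_j(x)$ consists of at most $k$ pieces, each lying on a loop of $\mathcal L$ contained in $A_j(x)$. Such a path is a $(k,v)$-circuit. By (F5) and the translation and scale invariance of the Brownian soup, this event has probability at least $1-q-o(1)$ as $N\to\infty$.

For fixed $x$, these events are independent as $j$ varies, since the annuli are disjoint. A union bound over $x$ and over subsets of $\{1,\dots,n\}$ gives

$$\limsup_{N\to\infty}\mathbb P\big(\mathrm{Bad}(n,k,v)\big)\le C4^n\,2^n\,q^{n/8}=C2^{-n}.\qquad∎$$

This value of $k$ is fixed from now on.

## 4. Flat annuli rarely contain circuits

**Lemma 6.** Let $K\supset\partial\Lambda$ be a compact connected subset of $G_N$. Suppose that $y\in\Lambda$, that $d(y,K)\ge4\rho$, and that $N\rho$ exceeds a universal constant. Then for all $t>0$,

$$\mathbb P\big(\text{some cluster of }\psi^K\text{ meets }D(y,\rho)\text{ and has }\operatorname{cap}_K>t\big)\le Ct^{-1/2}.$$

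*Proof.* A cutoff function equal to $1$ on $D(y,3\rho)$ and to $0$ outside $D(y,4\rho)$ shows that $\operatorname{cap}_K(G_N\cap\overline D(y,3\rho))\le t_0$, for a universal $t_0$. We may assume $t\ge t_0$. Let $o$ be a vertex nearest to $y$, and let $g=\operatorname{Var}\psi^K(o)$. Then $1/g\le t_0$.

Realise the clusters by a loop soup, as in (F2), and consider three increasing events:

- $E_1$ is the event in the statement.
- $E_2=\{\operatorname{cap}_K(\mathcal C_o)>t_0\}$. By (1), $\mathbb P(E_2)\ge\frac2\pi(gt_0)^{-1/2}$.
- $E_3$ is the event that the lattice steps of some loop go around $A(y;2\rho,3\rho)$. By (F5), $\mathbb P(E_3)\ge c$.

When all three occur, the clusters in $E_1$ and $E_2$ both leave $\overline D(y,3\rho)$. They therefore both meet the loop in $E_3$, and so they coincide. The Harris–FKG inequality for Poisson processes and (1) give

$$\mathbb P(E_1)\,\mathbb P(E_2)\,\mathbb P(E_3)\le\mathbb P\big(\operatorname{cap}_K(\mathcal C_o)>t\big)\le(gt)^{-1/2}.$$

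The factor $g^{-1/2}$ cancels, and the lemma follows. ∎

We also need an elementary lower bound on capacity. Suppose that $K$ and a connected set $F\subset G_N$ both cross an annulus $A(y;s,s')\subset\Lambda$, with $Ns\ge1$. Then

$$\operatorname{cap}_K(F)\ge\tfrac18\log(s'/s)-C. \tag{2}$$

To see this, take the boundaries of the lattice squares of half-side $j/N$, centred at a vertex nearest to $y$, for integers $2Ns\le j\le Ns'/2$. These contours are disjoint. The $j$th has $8j$ edges and meets both $K$ and $F$. By Cauchy–Schwarz, an admissible function has energy at least $1/(8j)$ on it. Summing over $j$ gives (2).

**Definition.** Put $m_0=\lceil4e^{18}\rceil$. Fix an $\eta$-pair and write $K=K^1\cup K^2$. Let $M\ge m_0$, $\delta>0$ and $v\in\mathbb R^2$. The annulus $A(x;r,2r)$ is **$(M,\delta,v)$-flat** if there is a planar path $\pi$ in its closure, joining its two boundary circles, such that:

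1. $D(x,2Mr)\subset V$, and both $K^1$ and $K^2$ meet $D(x,r)$;
2. $d(\pi,K)>r/m_0$;
3. $|h_i-v_i|\le\delta$ on $\Omega_M\cap G_N$, for $i=1,2$.

Here, for $m\ge m_0$, the set $\Omega_m$ is the component containing $\pi$ of the open set

$$\{y\in\mathbb R^2:|y-x|<mr,\ d(y,K)>r/m\}.$$

**Proposition 7.** There are universal constants $M\ge m_0$ and $\delta,\eta_0>0$ with the following property. Fix an $\eta$-pair and an $(M,\delta,v)$-flat annulus $A(x;r,2r)$ with $\eta\le\eta_0r$. Let $\psi_1,\psi_2$ be independent with the laws of $\psi^{K^1},\psi^{K^2}$. Then the fields $\varphi_i=h_i+\psi_i$ have a $(k,v)$-circuit in this annulus with probability at most $1/4$.

*Proof.* **Step 1: one piece of a circuit.** Let $m\ge m_0$ and $8m\le m'\le M$. Let $E(m,m')$ be the set of pairs of continuous functions $(f_1,f_2)$ on $G_N$ such that, for some $i$, a path on which $f_i$ has no zero starts in $\Omega_m$ and leaves $\Omega_{m'}$.

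We claim that if $m'/m$ exceeds a universal constant, and $\eta_0$ is small enough in terms of $M$, then

$$\mathbb P\big((\psi_1,\psi_2)\in E(m,m')\big)\le Cm^4\big(\log(m'/m)\big)^{-1/2}. \tag{3}$$

Consider such a path for $\psi_i$, started at $y_0\in\Omega_m$ and stopped at its first point $y_1\in\partial\Omega_{m'}$. There are two cases.

- Suppose $|y_1-x|=m'r$. Then the path and $K^i$ both cross $A(x;mr,m'r)$.
- Suppose $d(y_1,K)=r/m'$. A point of $K$ nearest to $y_1$ lies in $V$, so $d(y_1,K^i)\le r/m'+\eta\le2r/m'$. Also $|y_0-y_1|\ge r/m-r/m'\ge r/(2m)$. Hence the path and $K^i$ both cross $A(y_1;2r/m',r/(2m))$.

In both cases we used that $K^i$ is connected and contains $\partial\Lambda$. By (2), the cluster containing the path has $\operatorname{cap}_{K^i}$ at least $\frac18\log(m'/m)-C$.

Cover $\Omega_m$ by at most $Cm^4$ discs of radius $\rho=r/(4m)$ centred in $\Omega_m$, and apply Lemma 6 to each disc and each $i$. This proves (3). The conditions on the mesh hold because $Nr\ge r/\eta\ge1/\eta_0$.

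**Step 2: the whole circuit.** Choose $m_0<m_1<\dots<m_{k+1}$ growing so fast that (3) applies to each $(m_j,m_{j+1})$, with right side at most $1/(8(k+1))$. Put $m_*=m_{k+1}$ and $M=2m_*$, and then fix $\eta_0$ as required in Step 1. The set

$$E=\bigcup_{j=0}^kE(m_j,m_{j+1})$$

satisfies $\mathbb P((\psi_1,\psi_2)\in E)\le1/8$. Membership in $E$ depends only on the values of the two functions on $\overline\Omega_{m_*}$.

Suppose that a $(k,v)$-circuit exists. It meets $\pi\subset\Omega_{m_0}$. Started from a point of $\pi$, it consists of at most $k+1$ pieces, on each of which one of the $\varphi_i-v_i$ has no zero.

If $(\varphi_1-v_1,\varphi_2-v_2)\notin E$, then by induction the $j$th piece stays in $\Omega_{m_j}$. The whole circuit then avoids $K$. This is impossible, since $K^1$ crosses the annulus. Thus a circuit forces $(\varphi_1-v_1,\varphi_2-v_2)\in E$.

**Step 3: the tolerance.** Put

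$$g_i=h_i-v_i,\qquad \chi(y)=\big(1-4m_*\,d(y,\Omega_{m_*})/r\big)^+.$$

The support of $\chi$ lies in $\Omega_M$, where $|g_i|\le\delta$. Since $g_i$ is harmonic off $K^i$, and $\chi$ vanishes on $K^i$, we have $\int g_i'\,(\chi^2g_i)'=0$. Therefore

$$\mathcal E(\chi g_i)=\int g_i^2(\chi')^2\le\delta^2\cdot C(m_*rN)^2\Big(\frac{4m_*}{rN}\Big)^2\le Cm_*^4\delta^2.$$

By the Cameron–Martin formula and Pinsker's inequality, the laws of $(\psi_i)_{i=1,2}$ and $(\psi_i+\chi g_i)_{i=1,2}$ are at total variation distance at most $Cm_*^2\delta$. Choose $\delta$ so that this is at most $1/8$.

On $\overline\Omega_{m_*}$ we have $\psi_i+\chi g_i=\varphi_i-v_i$. So a circuit exists with probability at most $1/8+1/8$. ∎

The constants $M,\delta,\eta_0$ are fixed from now on.

## 5. A penetrating pair has many flat annuli

This section is deterministic. It is where the nonnegativity of $h_1$ and $h_2$ is used. The classical facts about conformal maps can be found in [Po]. Put $\mathcal V_n=(\delta\mathbb Z\cap[0,n])^2$.

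**Proposition 8.** For all $H>0$ and $n_0\ge1$, there are $n_1\ge n_0$ and $\eta_1>0$ with the following property. Take any penetrating $\eta$-pair with $\eta\le\eta_1$ and $h_1(0),h_2(0)\le H$. Then there exist $n\in[n_0,n_1]$, $x\in\mathcal X_n$ and $v\in\mathcal V_n$ such that at least $n/4$ of the annuli $A_1(x),\dots,A_n(x)$ are $(M,\delta,v)$-flat.

*Proof.* Suppose not. For each integer $l\ge n_0$, take a counterexample $(K^1_l,K^2_l,h_{1,l},h_{2,l})$ for $n_1=l$ and $\eta_1=1/l$. Its mesh size is at most $1/l$.

**Step 1: a limiting domain.** Along a subsequence, $K_l^i$ converges in the Hausdorff metric to a compact connected set $F^i\supset\partial\Lambda$. The definition of an $\eta$-pair gives $F^1\cap V=F^2\cap V$. The set $F=F^1\cup F^2$ is connected, avoids $D(0,1/2)$, and meets $\overline D(0,3/2)$.

Let $O$ be the component of $V\setminus F$ containing $0$. It is simply connected, because $F\cup V^c$ is connected and unbounded. By the discrete Harnack inequality and difference estimates [LL, Section 6.3], along a further subsequence $h_{i,l}$ converges locally uniformly in $O$ to a harmonic function $h_i^*\ge0$.

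**Step 2: a boundary point.** Let $f$ map the unit disc conformally onto $O$, with $f(0)=0$. For almost every $\zeta$ on the unit circle, the following hold:

- Both functions $h_i^*\circ f$ have finite nontangential limits $v_i^*\ge0$ at $\zeta$. This is Fatou's theorem.
- $\int_0^1|f'(t\zeta)|^2\,dt<\infty$. This follows from Fubini's theorem, since $O$ has finite area.

For such $\zeta$, put $\gamma(t)=f(t\zeta)$. By Cauchy–Schwarz, $\gamma(t)$ has a limit $x^*\in\partial O$ as $t\uparrow1$, and

$$|\gamma(t)-x^*|\le C_\zeta(1-t)^{1/2}. \tag{4}$$

With positive probability, Brownian motion from $0$ makes a loop around $A(0;3/2,2)$ before leaving $V$, and so hits $F$. Thus $\partial O\cap V$ has positive harmonic measure in $O$. We can therefore fix $\zeta$ as above with $x^*\in V$. Then $x^*\in F^1\cap F^2$ and $|x^*|\ge1/2$.

**Step 3: many crossings stay away from the boundary.** Put $t_n=1-8^{-n}$. Koebe's theorem gives $d(\gamma(t),\partial O)\ge\frac14(1-t)|\gamma'(t)|$. Hence

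$$\int_0^{t_n}\frac{|\gamma'(t)|}{d(\gamma(t),\partial O)}\,dt\le4n\log8\le9n. \tag{5}$$

For large $n$, choose $x=x_n\in\mathcal X_n$ with $|x-x^*|<2^{-n-1}$. By (4), $\gamma(t_n)\in D(x,2^{-n})$ for large $n$. Also $|\gamma(0)-x|>1/4$. So for each $3\le j\le n$, the path $\gamma|_{[0,t_n]}$ contains a crossing $\pi_j$ of $A_j(x)$ that lies in the closed annulus. We can take the time intervals of these crossings to have disjoint interiors.

Call $j$ *good* if $\pi_j$ contributes at most $18$ to the integral in (5). There are at least $n/2-2$ good indices.

Let $j$ be good, put $r=2^{-j}$, and let $y\in\pi_j$. One of the two parts into which $y$ divides $\pi_j$ has length at least $r/2$. Therefore

$$18\ge\int_0^{r/2}\frac{ds}{d(y,\partial O)+s}=\log\Big(1+\frac{r}{2\,d(y,\partial O)}\Big).$$

It follows that

$$d(\pi_j,F)\ge d(\pi_j,\partial O)\ge\frac r{2e^{18}}\ge\frac{2r}{m_0}. \tag{6}$$

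**Step 4: the harmonic functions are nearly constant near these crossings.** For good $j$, let $\Omega^*_j$ be the component containing $\pi_j$ of

$$\{y:|y-x|<2Mr,\ d(y,F)>r/(2M)\}.$$

If $j$ is large, independently of $n$, then $D(x,3Mr)\subset D(x^*,4Mr)\subset V$. In that case $\Omega_j^*\subset O$ and $d(\Omega_j^*,\partial O)\ge r/(2M)$.

The connected set $\Omega_j^*$ is covered by at most $CM^4$ discs of radius $r/(4M)$ centred in it. Each of these discs has universally bounded hyperbolic diameter in $O$. So the hyperbolic diameter of $\Omega_j^*$ in $O$ is at most $CM^4$.

The set $\Omega_j^*$ contains a point $\gamma(t)$ with $|\gamma(t)-x^*|\le3r$. This forces $t\to1$ as $j\to\infty$, uniformly in $n$. Points within bounded hyperbolic distance of $t\zeta$ approach $\zeta$ nontangentially as $t\to1$. Hence there is $j_0$, independent of $n$, such that every good $j\ge j_0$ satisfies $D(x,3Mr)\subset V$ and

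$$|h_i^*-v_i^*|\le\delta/4\quad\text{on }\Omega_j^*,\qquad i=1,2. \tag{7}$$

**Step 5: back to the lattice.** Choose $v\in(\delta\mathbb Z)^2$ with $v_i\ge0$ and $|v_i-v_i^*|\le\delta/2$. Fix $n\ge n_0$ so large that Step 3 applies, $v\in\mathcal V_n$, and $n/2-2-j_0\ge n/4$.

For all large $l$ in the subsequence, and all good $j\ge j_0$, the annulus $A_j(x)$ is flat for the $l$th pair, with $\pi=\pi_j$:

- Condition 1 holds because $D(x,3Mr)\subset V$ and $x^*\in F^1\cap F^2\cap D(x,r)$.
- Condition 2 follows from (6) and Hausdorff convergence.
- Hausdorff convergence also gives $\Omega_M\subset\Omega_j^*$. The set $\Omega_j^*$ is relatively compact in $O$, so condition 3 follows from (7) and locally uniform convergence.

For $l\ge n$ this contradicts the choice of the counterexamples. ∎

## 6. Proof of Theorem 3

Fix $H$ and $n_0$, and take $n_1,\eta_1$ from Proposition 8. Let $\eta\le\min(\eta_1,\eta_02^{-n_1})$, and consider any Markov $\eta$-pair.

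For $n\in[n_0,n_1]$ and $v\in\mathcal V_n$, let $\mathrm{Flat}(n,v)$ be the event that, for some $x\in\mathcal X_n$, at least $n/4$ of the annuli $A_1(x),\dots,A_n(x)$ are $(M,\delta,v)$-flat. This event depends only on the pair.

Condition on a pair in this event, and take the first such $x$ in a fixed ordering. By Proposition 7, the expected fraction of its flat annuli that contain a $(k,v)$-circuit is at most $1/4$. By Markov's inequality, with conditional probability at least $1/2$, at least half of them contain no such circuit. Thus

$$\mathbb P(\mathrm{Flat}(n,v))\le2\,\mathbb P(\mathrm{Bad}(n,k,v)).$$

The right side does not depend on the choice of the Markov pair.

Next, $h_i(0)\ge0$ and $\mathbb Eh_i(0)=\mathbb E\varphi_i(0)=a$. So $\mathbb P(h_i(0)>H)\le a/H$. Propositions 8 and 5 now give

$$\limsup_{N\to\infty}\ \sup\ \mathbb P(\text{the pair penetrates})\le\frac{2a}H+C\sum_{n\ge n_0}(1+n/\delta)^2\,2^{-n}.$$

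This holds for all sufficiently small $\eta$. The right side tends to $0$ as $H,n_0\to\infty$. ∎

## 7. From free fields to Brownian motion

### 7.1 A joint exploration

For a closed set $U\supset\partial\Lambda$, let $K^i(U)$ be the component containing $\partial\Lambda$ of $\{y\in G_N\cap U:\varphi_i(y)\ge0\}$. For deterministic $U$, this set is optional for $\varphi_i$.

Fix $0<\varepsilon<1/100$ and $N\ge1/\varepsilon$. Let $\mathcal Y=\{y\in\varepsilon\mathbb Z^2:1\le|y|\le3\}$. For $Y\subset\mathcal Y$, put

$$U(Y)=(\overline\Lambda\setminus V)\cup\bigcup_{y\in Y}\overline D(y,4\varepsilon).$$

Start with $Y_0=\varnothing$, and define

$$Y_{s+1}=\{y\in\mathcal Y:\ K^1(U(Y_s))\text{ and }K^2(U(Y_s))\text{ both meet }\overline D(y,3\varepsilon)\}.$$

These sets increase, so they stabilise at some $Y_*$. Put $U_*=U(Y_*)$ and $K^i=K^i(U_*)$. Let $h_i\ge0$ be the harmonic extension of $\varphi_i|_{K^i}$.

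**Lemma 9.** The quadruple $(K^1,K^2,h_1,h_2)$ is a Markov $7\varepsilon$-pair. Moreover, if $|p|\ge5/4$ and both $K^1$ and $K^2$ meet $D(p,2\varepsilon)$, then

$$D(p,3\varepsilon)\cap\overline\Lambda\subset U_*. \tag{8}$$

*Proof.* The set $U_*$ avoids $D(0,1/2)$. A point of $K^i\cap V$ lies within $4\varepsilon$ of some $y\in Y_*$, and hence within $7\varepsilon$ of $K^{3-i}$. So we have a $7\varepsilon$-pair.

Fix a deterministic $Y\subset\mathcal Y$. For $Y'\subset Y$, the set $K^i(U(Y'))$ is the component containing $\partial\Lambda$ of $K^i(U(Y))\cap U(Y')$. Knowing $K^1(U(Y))$ and $K^2(U(Y))$, we can therefore run the recursion until it stabilises or produces a set not contained in $Y$. So these two sets determine the event $\{Y_*=Y\}$. Apply (F1) to each of the two independent fields, restrict to this event, and sum over the finitely many $Y$. This proves that the pair is Markov.

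If $|p|>5/2$, then (8) holds because $D(p,3\varepsilon)$ avoids $V$. Otherwise, choose $y\in\mathcal Y$ within $\varepsilon$ of $p$. Both sets $K^i$ meet $\overline D(y,3\varepsilon)$, so $y\in Y_*$, which gives (8). ∎

By (8), a path from $\partial\Lambda$ on which both fields are nonnegative stays in $K^1\cap K^2$ until it reaches $\overline D(0,3/2)$. This proves the consequence stated after Theorem 3.

### 7.2 The exploration follows any common continuum

Let $\nu_t$ be the $\sigma$-finite law of planar Brownian motion of duration $t$ started from Lebesgue measure.

**Proposition 10.** For every $t>0$, and for $\nu_t\otimes\nu_t$-almost every pair of paths, the intersection of their ranges contains no continuum.

*Proof.* Suppose otherwise. Every continuum crosses some annulus $A(z;s,5s)$ with rational centre and radius. By translation and scaling, there are then $t>0$ and an integer $R\ge6$ for which the following set $\mathcal S$ has positive $\nu_t\otimes\nu_t$-measure. It consists of the pairs of paths in $\Lambda=(-R,R)^2$ whose intersection contains a continuum crossing $A(0;1,5)$.

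Take $a=1$. We show that the pair of Lemma 9 penetrates with probability bounded below, independently of $\varepsilon$, along a sequence $N\to\infty$. This contradicts Theorem 3.

**Step 1: random walks on which the fields are positive.** Let $S$ be the set of vertices in $D(0,1)$. There are at least $N$ disjoint horizontal lattice paths from $S$ to $\partial\Lambda$, each with at most $RN$ edges. Hence $\operatorname{cap}_{\partial\Lambda}(S)\ge1/R$.

Apply (F2) with $u=1$ to both fields. With probability at least $c_R=(1-e^{-1/(2R)})^2$, each field has an excursion hitting $S$. Condition on this event, and choose one such excursion uniformly for each field.

We obtain independent simple random walks $X^1_N,X^2_N$ started in $S$, which we interpolate linearly. Up to its hitting time of $\partial\Lambda$, the walk $X^i_N$ meets no zero of $\varphi_i$. Since $\varphi_i=1$ on $\partial\Lambda$, we have $\varphi_i>0$ along this stopped walk.

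Continue the walks independently after they hit $\partial\Lambda$, and rescale time diffusively. Pass to a subsequence along which their initial laws converge. By the theorems of Donsker and Skorokhod, we may assume that $X_N^i\to B^i$ locally uniformly, almost surely. Here $B^1,B^2$ are independent Brownian motions started in $\overline D(0,1)$. For each $N$, we sample the fields from their conditional law given the walks.

**Step 2: an event of positive probability.** Let $\mathcal H$ be the event that the restrictions of $B^1,B^2$ to $[1,1+t]$ form a pair in $\mathcal S$, and that for each $i$ there are times $1+t<\sigma_i<\sigma_i'<\sigma_i''$ such that:

- $B^i[0,\sigma_i']\subset\Lambda$;
- $B^i|_{[\sigma_i,\sigma_i']}$ stably encircles $A(0;3.2,3.8)$;
- $|B^i|>5/2$ on $[\sigma_i,\sigma_i'']$, and $B^i_{\sigma_i''}\notin\overline\Lambda$.

Brownian motion killed on $\partial\Lambda$ has a positive density throughout $\Lambda$ at time $1$. The Markov property and the support theorem therefore give $\mathbb P(\mathcal H)>0$. The event $\mathcal H$ does not depend on $\varepsilon$.

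Work on $\mathcal H$. A continuum crossing an annulus contains a subcontinuum that crosses it within the closed annulus. So $B^1[1,1+t]\cap B^2[1,1+t]$ contains a continuum $\Gamma\subset\{5/4\le|y|\le5\}$ meeting both boundary circles. In turn, $\Gamma$ contains a continuum $\Gamma_0\subset\{3\le|y|\le4\}$ meeting both boundary circles.

Fix $\varepsilon$. Divide $[1,1+t]$ into finitely many equal closed intervals $J$, so short that $\operatorname{diam}B^i(J)<\varepsilon$ for all $i$ and $J$. Almost surely on $\mathcal H$, the following hold for all large $N$ and both $i$:

(i) $|X_N^i-B^i|<\varepsilon$ on $[1,1+t]$, and $X^i_N[0,\sigma_i']\subset\Lambda$.

(ii) If $B^i(J)$ meets $B^i(J')$, then $X_N^i(J)$ meets $X_N^i(J')$.

(iii) $K^i$ contains a closed path going around $A(0;3.2,3.8)$.

Statement (i) follows from uniform convergence. Statement (ii) is trivial for equal or adjacent intervals. For disjoint intervals it follows from Lemma 4, applied to the countably many possible pairs. For (iii), the part of $X_N^i$ from time $\sigma_i$ until it hits $\partial\Lambda$ avoids $V$ and has $\varphi_i>0$. It therefore lies in $K^i$, and it contains the required closed path.

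**Step 3: following $\Gamma$.** Call $p\in\Gamma$ *reached* if, for both $i$,

$$X_N^i(J)\subset K^i\quad\text{for every }J\text{ with }p\in B^i(J).$$

We first show that every point of $\Gamma_0$ is reached. Fix $i$, and take the union of the sets $X_N^i(J)$ over all $J$ such that $B^i(J)$ meets $\Gamma_0$. The corresponding finitely many closed sets $B^i(J)$ cover the connected set $\Gamma_0$, so this union is connected by (ii). By (i), it avoids $V$, has $\varphi_i>0$, and crosses $A(0;3.2,3.8)$. By (iii), it meets $K^i$. Hence it lies in $K^i$.

Next we show that being reached is a locally constant property on $\Gamma$. Fix $p\in\Gamma$. The sets $B^i(J)$ are closed and finite in number. So for all $p'\in\Gamma$ close enough to $p$,

$$p'\in B^i(J)\ \Longrightarrow\ p\in B^i(J)\qquad\text{for all }i,J.$$

If $p$ is reached, then so is every such $p'$.

Conversely, suppose that such a $p'$ is reached. For each $i$, choose $J_i$ with $p'\in B^i(J_i)$. Then $p\in B^i(J_i)$, and $X_N^i(J_i)\subset K^i\cap D(p,2\varepsilon)$. Thus (8) holds at $p$. Now let $J$ be any interval with $p\in B^i(J)$. The connected set $X_N^i(J)$ lies in $D(p,2\varepsilon)\cap\Lambda\subset U_*$ and has $\varphi_i>0$. It meets $X_N^i(J_i)$ by (ii). So it lies in $K^i$, and $p$ is reached.

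Since $\Gamma$ is connected, all its points are reached. One of them has modulus $5/4$, so the pair penetrates.

By Fatou's lemma, for every $\varepsilon\in(0,1/100)$ the unconditioned probabilities satisfy

$$\limsup_{N\to\infty}\mathbb P(\text{the pair of Lemma 9 penetrates})\ge c_R\,\mathbb P(\mathcal H)>0.$$

Letting $\varepsilon\downarrow0$ contradicts Theorem 3. ∎

## 8. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By extending the shorter path, Proposition 10 also holds for two different durations.

Take rationals $0<p<q<p'<q'$. The joint law of $B|_{[p,q]}$ and $B|_{[p',q']}$ is absolutely continuous with respect to $\nu_{q-p}\otimes\nu_{q'-p'}$. So almost surely none of the countably many compact sets $B[p,q]\cap B[p',q']$ contains a continuum. Together with $\{B_0\}$, these sets cover $\mathcal D$.

We now use three facts from dimension theory [HW, Chapter II]:

- A nonempty compact metric space containing no continuum is zero-dimensional.
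- A separable metric space that is a countable union of closed zero-dimensional subsets is zero-dimensional.
- A nonempty subspace of a zero-dimensional space is zero-dimensional.

Hence $\mathcal D$ is zero-dimensional, and in particular totally disconnected.

For two independent motions, apply the same argument to the sets $B^1[1/n,n]\cap B^2[1/n,n]$, for $n\ge2$, and the two starting points. ∎

*Proof of Corollary 2.* The set $\mathcal D$ is the union of the compact sets $B[p,q]\cap B[p',q']$ over rationals $0\le p<q<p'<q'$.

(a) Every nonempty relatively open subset of a continuum contains a continuum. By Theorem 1, each of the compact sets above therefore meets $\Gamma$ in a nowhere dense subset of $\Gamma$. Apply Baire's theorem.

(b) A zero-dimensional set cannot disconnect a planar domain [HW, Chapter IV]. So $\mathbb R^2\setminus\mathcal D$ is connected and locally connected. It is a $G_\delta$ set, hence completely metrisable. By the Mazurkiewicz–Moore–Menger theorem [Ku, §50], it is arcwise connected.

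(c) Couple the rescaled walks so that they converge uniformly, almost surely, to independent Brownian motions on $[0,1]$. Suppose that along a subsequence the rescaled intersections contained connected sets with diameter bounded below. A Hausdorff limit of these sets would be a continuum in $B^1[0,1]\cap B^2[0,1]$. By Theorem 1, this has probability zero. ∎

**Remark.** The compactness argument in Proposition 8 gives no rate in Theorem 3 or in Corollary 2(c). Also, the arcs in Corollary 2(b) may meet the path in infinitely many simple points. Whether any two complementary components of $B[0,1]$ can be joined through finitely many points of the path is a separate question from [MP], which is not settled here.
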